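\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\PC}{\operatorname{Pl-\#CSP}}
\newcommand{\PCu}{\operatorname{Pl^{\pm}-\#CSP}}
\newcommand{\PH}{\operatorname{Pl-Holant}}
\newcommand{\PHu}{\operatorname{Pl^{\pm}-Holant}}
\newcommand{\Search}{\operatorname{Search}}

\title{Planar \#CSP Has No Dichotomy on Domain Size Three -- A Small Cancellation Viewpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every planar \#CSP on the Boolean domain is either polynomial-time computable or \#P-hard, and one can decide which. We prove that, under standard assumptions, both halves of this statement fail on every domain of size at least three. Every NP search problem with unique witnesses is polynomial-time equivalent to the planar \#CSP of one integer-valued function on three elements. Thus one such problem is equivalent to integer factoring, and there is no dichotomy unless $\mathrm P=\mathrm{UP}$. We also reduce the word problem for groups to deciding tractability on three elements. This second result holds even when constraints may be reflected, which is the setting of Cai and Young's theorem on quantum isomorphism. Both results rest on a decomposition theorem, proved by small cancellation, that extracts from an arbitrary planar instance a correctly assembled tiling of its undetermined part.
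\end{abstract}

\section{Introduction}

\paragraph*{Counting Dichotomies.}
A finite set $\mathcal F$ of functions on a finite domain defines a counting constraint satisfaction problem \#CSP$(\mathcal F)$. On unrestricted instances these problems are understood on every domain. Each is in FP or is \#P-hard, by theorems of Bulatov~\cite{bulatov} and Dyer and Richerby~\cite{dr} for relations, and of Cai and Chen~\cite{caichen} for complex weights. The criterion is decidable~\cite{dr,lmdec}. Boolean Holant problems on general graphs also have a decidable dichotomy~\cite{shaocai,lmw}.

\paragraph*{Planar Instances.}
Planarity brings new algorithms, above all Valiant's holographic algorithms with matchgates~\cite{valiant}. For Boolean planar \#CSP, Guo and Williams~\cite{gw} (for symmetric functions) and Cai and Fu~\cite{caifu} (in general) proved a dichotomy with an explicit criterion, in which matchgates account for all additional tractable cases. On larger domains the known classifications concern graph homomorphisms. Cai and Maran~\cite{cm} treated domain size three, and Liu and Meng~\cite{lmplanar} and Cai and Tang~\cite{ct} recently treated all nonnegative symmetric matrices. For planar Boolean Holant there is a dichotomy for symmetric signatures~\cite{cfgw}.

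\paragraph*{Quantum Isomorphism.}
Extending a theorem of Man\v{c}inska and Roberson~\cite{mr}, Cai and Young~\cite{cy} showed that two sets of real-valued functions agree on all planar instances exactly when they are quantum isomorphic. They pointed to the classification of planar \#CSP beyond the Boolean domain as open, and proposed quantum groups as a route to it. Cai, Maran and Young~\cite{cmy} later found an obstacle on that route: the existence of certain planar gadgets is undecidable. Their result limits a proof method. It leaves open whether the classification itself exists.

\paragraph*{Our Results.}
We show that it does not, starting with the first open domain size.

\begin{theorem*}[Theorems \ref{thm:search} and \ref{thm:word}, informal]
On any domain of size at least three, planar \#CSP with one integer-valued function realizes the complexity of every NP search problem with unique witnesses. Whether such a problem is tractable is undecidable, unless $\mathrm{FP}=\#\mathrm P$.
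\end{theorem*}

By~\cite{caifu}, the number three is optimal in both statements. The cause is not quantum symmetry. A quantum permutation matrix of order three has commuting entries~\cite{wang}, so quantum isomorphism on three elements is ordinary isomorphism.

Two conventions for planar instances are in use. In the usual one, each constraint lists its variables counterclockwise. In that of~\cite{cy}, each constraint may use either direction. The equivalence with search problems is proved for the first convention only. Undecidability is proved for both, and it also holds for planar Boolean Holant with integer values.

The difficulty is the upper bound. An instance may connect the inputs of our functions in any planar way, and three elements leave no room to label inputs by their intended use. In \autoref{sec:cables} we replace each input by a long \emph{cable}. Its labels are spelled in a free product of groups of order two, whose generators come from the undetermined variables of the instance itself. Euler's formula then lets us rewire the undetermined cables so that all of them are connected as intended.

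In \autoref{sec:word} we use this to make the signs in a partition function cancel exactly when a given word is nontrivial in a group. In \autoref{sec:search} we treat search problems. The decomposition says nothing about determined cables, so an instance can still corrupt a computation by fixing parts of it to wrong values. We therefore give each bit of the witness its own verifier, which cannot be corrupted as long as that bit is undetermined.

Several ingredients are classical. The use of Euler's formula and of long words with short overlaps comes from small cancellation theory~\cite{ls}. The walls of \autoref{sec:search} imitate geometric proofs of the Novikov--Boone theorem~\cite{rotman}. Encoding a word problem in a central sign is an idea from Slofstra's work on nonlocal games~\cite{slofstra}. Euler's formula was used for a planar Holant algorithm in~\cite{cfgw}.

\section{Preliminaries}

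\subsection{Constraint functions, \#CSP and Holant}

An instance of \#CSP$(\mathcal F)$ on domain $[q]$ consists of variables and constraints, each constraint applying a function in $\mathcal F$ to a tuple of variables. Its value $Z$ is the sum, over all assignments to the variables, of the product of the constraints.

\begin{definition}[$\PC$, $\PCu$]
A \emph{planar instance} comes with an embedding of its variable--constraint incidence multigraph in the sphere. In $\PC(\mathcal F)$, the edges at each constraint occur counterclockwise in the order of its inputs. In $\PCu(\mathcal F)$, they may occur in either direction at each constraint. Requiring every variable to have degree two gives $\PH(\mathcal F)$ and $\PHu(\mathcal F)$.
\end{definition}

A variable of degree zero contributes a factor $q$, and we ignore such variables. All reductions are polynomial-time Turing reductions. We need one known hard problem.

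\begin{lemma}[\cite{gw}]\label{lem:hard}
Boolean $\PC$ with the two functions $(-1)^{\alpha\beta}$ and $2^{\alpha}$ is \#P-hard.
\end{lemma}

Indeed, by~\cite{gw} a set of symmetric functions is \#P-hard unless all are affine, all are of product type, or all become matchgates under the Hadamard transform. The first function is not of product type. The second is not affine, and its transform $(3,-1)$ violates the parity condition for matchgates.

\subsection{Search problems and the main theorems}

A \emph{verifier} is a polynomial-time predicate $V(x,y)$, where $|y|$ is a fixed positive polynomial in $|x|$. It is \emph{unambiguous} if each $x$ has at most one \emph{witness} $y$ with $V(x,y)=1$. The function $\Search_V$ then maps $x$ to its witness, or to $\bot$ if there is none. The class UP consists of the languages with unambiguous verifiers.

\begin{theorem}\label{thm:search}
Let $q\ge3$. For every unambiguous verifier $V$ there is an integer-valued function $F$ on domain $[q]$ such that $\PC(F)$ is equivalent to $\Search_V$.
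\end{theorem}

\begin{theorem}\label{thm:word}
Let $q\ge 3$, and let $G$ be a finitely presented group. From a word $w$ in its generators one can compute an integer-valued function $F_w$ on domain $[q]$, and a finite set $\mathcal B_w$ of integer-valued Boolean functions, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $w=1$ in $G$, then $\PC(F_w)$ and $\PH(\mathcal B_w)$ are \#P-hard.
\item If $w\ne1$ in $G$, then $\PCu(F_w)$ and $\PHu(\mathcal B_w)$ are in FP.
\item Without planarity, both problems are \#P-hard for every $w$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $q\ge3$ and consider single integer-valued functions $F$ on $[q]$.
\begin{enumerate}[label=(\roman*)]
\item For some $F$, the problem $\PC(F)$ is equivalent to integer factoring.
\item If $\mathrm P\ne\mathrm{UP}$, then for some $F$ it is neither in FP nor \#P-hard.
\item If $\mathrm{FP}\ne\#\mathrm P$, then the set of $F$ whose planar problem is in FP is not recursively enumerable, in either convention.
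\end{enumerate}
\end{corollary}

\subsection{Parallel edges in plane graphs}

A \emph{corner} of a plane multigraph is the angle between two consecutive half-edges at a vertex.

\begin{lemma}\label{lem:euler}
Let $X$ be a nonempty plane multigraph of minimum degree at least $L\ge2$, with one marked corner at each vertex. Suppose no unmarked corner lies between the two ends of one loop. Then there are distinct edges $e_1,\dots,e_k$ with $k>L/10$ such that each pair $e_i,e_{i+1}$ bounds a face of $X$ of length two containing no marked corner.
\end{lemma}
\begin{proof}
Choose an innermost component, that is, one with a face containing all other components. Let it have $N$ vertices and $E$ edges, and so $2-N+E$ faces. Call a face of this component \emph{special} if it is that face or contains a marked corner. There are at most $N+1$ special faces. Every other face is a face of $X$ and has length at least two. If $B$ of these have length two, then
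\[
2E\ge 3(2-N+E)-2(N+1)-B,
\]
so $E-B<5N$.

Link two edges when they bound one of these $B$ faces. Each edge has at most two links. The links form no cycle, since a cycle would pass through every corner of some vertex, including the marked one. They therefore partition the edges into $E-B$ paths. As $E\ge LN/2$, one path has more than $L/10$ edges.
\end{proof}

\section{The Cable Decomposition}\label{sec:cables}

\subsection{Tile systems}

\begin{definition}[Tile system, tiling]
A \emph{tile system} consists of an integer $m$, a finite set of \emph{types} and a finite set of \emph{tiles}. A tile has a finite set of Boolean variables, called its \emph{bits}, an integer-valued \emph{weight} function of these bits that is not identically zero, and a nonempty counterclockwise list of \emph{ports}. A port has a type, a direction (\emph{in} or \emph{out}), and an $m$-tuple whose entries are bits of the tile or the constant $0$. Every bit occurs in some port.

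A \emph{tiling} is a plane multigraph whose vertices are copies of tiles, and whose edges pair each out-port with an in-port of the same type. Its \emph{value} is the sum of the product of the weights, over all assignments to the bits that give equal tuples at the two ends of every edge.
\end{definition}

We encode a port by a word in the symbols $z_1,\dots,z_m$, $\bar z_1,\dots,\bar z_m$ and $\tau$. These stand for the entries of its tuple, their negations, and the constant $1$. Put
\[
u_i=z_i\,\tau\, z_i\,\tau,\qquad v_i=\bar z_i\,\tau\,\bar z_i\,\tau,\qquad
\mu_i(n)=u_i\,v_i^{\,n}\,u_i^{\,n+1}\,v_i .
\]

\begin{definition}[$C_\kappa$, $f_T$, $F_T$]
A word $\mu_i(n)$ is a \emph{marker} with parameter $n$. An $(i,j)$-\emph{packet} is a word $\mu_i(n)\,z_j\,\mu_i(n')\,z_j\,\mu_i(n'')$. A \emph{round} is a concatenation of one $(i,j)$-packet for each $(i,j)\in[m]^2$. For each type $\kappa$, the word $C_\kappa$ is a concatenation of $50m$ rounds. The parameters of all markers in all these words are distinct even integers in $[M,2M]$, for a sufficiently large constant $M\ge10$.

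For a tile $T$, write $C_\kappa$ for each out-port of type $\kappa$ and its reversal for each in-port, in the order of the ports. Each assignment to the bits of $T$ turns this word into a different Boolean string. The Boolean function $f_T$ maps that string to the weight of the assignment, and maps all other strings to $0$. Finally, set
\[
\varphi_0=(0,0,1,0,\dots,0),\qquad \varphi_1=2^{-1/2}(1,-1,0,\dots,0),\qquad
F_T=\sum_{\mathbf a} f_T(\mathbf a)\,\varphi_{a_1}\otimes\varphi_{a_2}\otimes\cdots .
\]
\end{definition}

Each symbol occurs an even number of times in $C_\kappa$. Hence $f_T$ is supported on strings of even Hamming weight, and $F_T$ is a rational-valued function on domain $[q]$.

Consider an instance over the functions $F_T$. We call its variables \emph{junctions} and the inputs of its constraints \emph{terminals}. The terminals belonging to one port form a \emph{cable}. An assignment to the bits of all constraints gives each terminal a Boolean value. Expanding every $F_T$ and summing over the junctions gives
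\begin{equation}\label{eq:expand}
Z=\sum_{\text{bit assignments}}\ \prod_{\text{tiles}}\text{weight}\ \prod_{\text{junctions}}\theta,
\end{equation}
where, for a junction of degree $d$ whose terminals have values $a_1,\dots,a_d$,
\[
\theta=\sum_{x\in[q]}\prod_{i=1}^d\varphi_{a_i}(x)=
\begin{cases}1&\text{if all }a_i=0,\\ 2^{1-d/2}&\text{if all }a_i=1\text{ and $d$ is even},\\ 0&\text{otherwise.}\end{cases}
\]
For $d=2$ this is Boolean equality. So Boolean Holant instances over the $f_T$ are the case of \eqref{eq:expand} in which every junction has degree two.

\begin{lemma}\label{lem:encode}
\begin{enumerate}[label=(\roman*)]
\item Computing the value of a tiling reduces to $\PH(\{f_T\})$, which reduces to $\PC(\{F_T\})$.
\item One can compute a single integer-valued $F$ whose \#CSP is equivalent to that of $\{F_T\}$, in either planar convention and also without planarity.
\end{enumerate}
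\end{lemma}
\begin{proof}
For (i), replace each edge by parallel strands joining the terminals of its two cables, with a junction of degree two on each strand. One cable is the reversal of the other, so the strands join equal symbols. They enforce exactly the equality of the two tuples.

For (ii), let $F$ be the tensor product of all $F_T$, with denominators cleared. Splitting an $F$-constraint into its factors gives one reduction. For the other, we must dispose of an unwanted factor $F_T$. Choose an assignment to its bits with nonzero weight. Give each terminal of value $0$ a new junction of its own, and attach all terminals of value $1$ to one new junction. This is planar. Junctions of degree one force the value $0$, so only the chosen assignment contributes to \eqref{eq:expand}. The factor therefore contributes a fixed nonzero constant.
\end{proof}

\subsection{States and words}

Every nonzero term of \eqref{eq:expand} satisfies the following \emph{linear conditions}: the terminals at each junction are equal, and they are $0$ if its degree is odd. We allow further conditions that prescribe the values of some bits.

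All of these conditions are equalities, disequalities or constants, so they can be solved in polynomial time. If they are consistent, their solutions are parametrized by independent Boolean \emph{parameters}. Each bit or terminal then equals $0$, $1$, $X$ or $1-X$ for a single parameter $X$. We call this expression its \emph{state}. A bit is \emph{live} if its state is not constant, and a port or cable is live if its tuple contains a live bit.

Let $\Lambda$ be the free product of groups of order two with one generator, or \emph{letter}, for each state other than $0$. Write $t$ for the letter of state $1$, and let state $0$ stand for the identity. If $x$ is the letter of a nonconstant state, write $\bar x$ for the letter of its negation. These are different letters. A word is \emph{reduced} if no two adjacent letters are equal. Each element of $\Lambda$ has a unique reduced word, and its inverse is the reversal of that word.

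For a type $\kappa$ and an $m$-tuple $\sigma$ of states, let $c(\kappa,\sigma)$ be the reduced word obtained from $C_\kappa$ by substituting $\sigma$. Put $L=1200m^2M$.

\begin{lemma}\label{lem:words}
If all entries of $\sigma$ are constant, then $c(\kappa,\sigma)$ is empty. Otherwise it has length at least $L$. A word of length greater than $L/10$ occurs at most once in the family of all words $c(\kappa,\sigma)$ and their reversals. That is, it determines $\kappa$, $\sigma$, the direction and its own position.
\end{lemma}
\begin{proof}
If $\sigma_i$ is constant, then $u_i$ and $v_i$ become even powers of $t$. Every $(i,j)$-packet then becomes $\sigma_j\sigma_j=1$. This proves the first claim.

If $\sigma_i$ is a nonconstant letter $x$, a marker becomes the reduced word
\[
x\,t\;\underbrace{x\,t\,(\bar x\,t)^{2n}\,(x\,t)^{2n+2}\,\bar x}_{\text{core}}\;t\,\bar x\,t .
\]
Every surviving packet begins with a nonconstant letter and ends with $t$, so nothing cancels between packets. Within a packet, two markers meet as $\cdots\bar x\,t\cdot\sigma_j\cdot x\,t\,x\cdots$. If $\sigma_j=t$, one pair of letters cancels. If $\sigma_j=x$, two pairs cancel. In both cases cancellation stops at $\bar x\,x$, and otherwise there is none. So all cores survive.

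A round contains between $3m$ and $3m^2$ surviving markers. Its reduced length is therefore between $24mM$ and $54m^2M$. Hence $c(\kappa,\sigma)$ has length at least $L$, and every subword of length greater than $L/10=120m^2M$ contains a whole round.

Now delete the letters $t$ and consider the maximal runs of equal letters. Each core contributes two runs, of lengths $2n$ and $2n+2$, and contains the letters that delimit them. All other runs have length at most five. The lengths of the long runs are distinct across all markers of all types. Thus a core, wherever it occurs in the family, identifies the type, the marker, the direction and the letter $\sigma_i$.

Suppose a word containing a whole round occurs twice in the family. Choose $i$ with $\sigma_i$ nonconstant in the first occurrence. For each $j$, the word contains the first two cores of an $(i,j)$-packet. These are the same cores in the second occurrence. The group element between them is $t\bar xt\,\sigma_j\,xt$, which determines $\sigma_j$. So both occurrences have the same $\kappa$, $\sigma$ and direction, and the cores fix the position.
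\end{proof}

\subsection{Rewiring the live cables}

In an instance of $\PCu$, we regard a clockwise copy of a tile as its \emph{mirror tile}, which has the ports in reverse order and has in and out exchanged. Instances of $\PC$ contain no mirror tiles.

\begin{theorem}[Cable decomposition]\label{thm:cable}
Given a planar instance and consistent linear conditions, one can compute in polynomial time a plane multigraph on the same tiles, with the same cyclic orders, whose edges pair up exactly the live ports. Each edge joins an out-port and an in-port that have the same type and the same tuple of states.
\end{theorem}
\begin{proof}
Draw the tiles as disjoint discs, and label each terminal by its state. Delete all terminals of state $0$. Every remaining junction has even degree, and its terminals have the same letter. Replace it by noncrossing arcs pairing those terminals.

Whenever two consecutive terminals of one cable have the same letter, delete both and splice their arcs, discarding any closed curve that results. By \autoref{lem:words}, only the live cables remain. Read counterclockwise, each spells a word $c(\kappa,\sigma)$ if it is an out-port, and the reversal of such a word if it is an in-port.

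Call two cables \emph{zipped} if their words are mutual reversals and all corresponding terminals are joined by parallel arcs. Suppose some cable is not zipped. Form the plane multigraph whose vertices are the unzipped cables, each contracted to a point, and whose edges are their arcs. At each vertex, mark the corner facing its tile. The words are reduced, so \autoref{lem:euler} applies. It gives more than $L/10$ consecutive terminals of a cable $O$ that are joined, in the opposite rotational order, to consecutive terminals of a cable $I$.

By \autoref{lem:words}, the two cables have the same type and states and have opposite directions. In particular $O\ne I$. Moreover, the joined terminals are in corresponding positions.

We extend these parallel arcs one position at a time. Suppose the next two corresponding terminals are not joined to each other. They have the same letter, and their arcs border the face running along the last parallel arc. Cut both arcs in this face, join the two terminals, and join their former partners. This keeps the drawing planar, joins only equal letters, and leaves zipped cables unchanged. Eventually $O$ and $I$ are zipped.

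Repeat until all cables are zipped, and replace each zipped pair by one edge.
\end{proof}

We call this graph the \emph{live graph}. It need not be a subgraph of the instance. What matters is that it is planar, and that the two tuples on each edge are equal in \emph{every} solution of the linear conditions.

\section{Tractability Encodes the Word Problem}\label{sec:word}

We prove \autoref{thm:word}. Let $G=\langle S_0\mid R\rangle$, with nonempty relators. Add two generators to form $S=S_0\cup\{a,b\}$, and put
\[
v=waw^{-1}a^{-1},\qquad r_w=bvb^{-1}v^{-1}.
\]
If $w=1$ in $G$, then $r_w=1$ in $\langle S\mid R\rangle$.

\begin{lemma}\label{lem:sign}
If $w\ne1$ in $G$, there are invertible linear operators $(g_s)_{s\in S}$ on a nonzero real vector space such that $r(g)=I$ for all $r\in R$ and $r_w(g)=-I$.
\end{lemma}
\begin{proof}
The element $v$ has infinite order in $H=G*\langle a\rangle$. So there is a function $\epsilon:H\to\{\pm1\}$ with $\epsilon(vh)=-\epsilon(h)$ for all $h$. Let $H$ act by left multiplication on the space with basis $H$, and let $b$ act diagonally by $\epsilon$. Then $bvb^{-1}=-v$.
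\end{proof}

Take $m=2$ and the types $S\cup\{o\}$. A word over $S^{\pm1}$ specifies a list of ports: an out-port of type $s$ for each letter $s$, and an in-port for each letter $s^{-1}$, all with tuple $(\alpha,\beta)$. A \emph{handle} for a bit $\gamma$ is an out-port followed by an in-port, both of type $o$ with tuple $(\gamma,0)$. The tiles are as follows.
\begin{itemize}
\item For $r\in R\cup R^{-1}$, the tile $T_r$ has the ports of $r$ and weight $1$.
\item The tile $T_*$ has the ports of $r_w$, then a handle for $\alpha$, then a handle for $\beta$. Its weight is $(-1)^{\alpha\beta}$.
\item The tile $T_o$ has one handle, for its only bit $\alpha$, and weight $2^\alpha$.
\end{itemize}
Let $\mathcal B_w=\{f_T\}$, and let $F_w$ be the function given by \autoref{lem:encode}.

\begin{proof}[Proof of \autoref{thm:word}]
Suppose $w=1$. By van Kampen's lemma in dual form~\cite{ls}, the $S$-ports of one copy of $T_*$ can be closed off in a planar way using tiles $T_r$. Keep the connected component of $T_*$. All its tiles share the same $(\alpha,\beta)$. It therefore acts as one tile of weight $(-1)^{\alpha\beta}$ with just the two handles.

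Given an instance of the problem in \autoref{lem:hard}, replace its binary constraints by this gadget and its unary constraints by $T_o$. Around each variable, join the handles in a cycle. The result is a tiling with the same value, which proves (i). Without planarity we can close the $S$-ports of $T_*$ against each other, because every generator has exponent sum zero in $r_w$. This proves (iii).

Now suppose $w\ne1$, and consider a planar instance, possibly with mirror tiles. If the linear conditions are inconsistent, then $Z=0$. Otherwise form the live graph and delete its edges of type $o$. Consider a connected component that has an edge. All its tiles have the same pair of states $(\alpha,\beta)$, and all their $S$-ports are used.

Label each edge of type $s$ by $g_s$. The counterclockwise product around a tile is $-I$ for $T_*$ or its mirror tile, and $I$ for every other tile. These values are central, so contracting an edge multiplies the values at its two ends. After contracting a spanning tree we have one vertex with noncrossing loops, whose product is $I$. Hence the component contains an even number of copies of $T_*$ and its mirror tile, and their signs $(-1)^{\alpha\beta}$ cancel.

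Every other copy of $T_*$ or its mirror tile has two constant bits, and contributes a constant sign. Each remaining factor in \eqref{eq:expand} depends on at most one parameter. So $Z$ is a constant times a product of sums with two terms each. This proves (ii).
\end{proof}

\section{Planar \#CSP Realizes Unambiguous Search}\label{sec:search}

Fix an unambiguous verifier $V$. By the parsimonious Cook--Levin reduction, each input $x$ gives a 3-CNF formula $\Phi_x(y_1,\dots,y_n)$. Its satisfying assignments correspond to the witnesses for $x$, by a bijection computable in polynomial time in both directions.

Our tiles are overlays of square \emph{cells}. A cell has one bit, and has labelled ports on some of its sides, at least one. Each cell belongs to one of nine \emph{layers}. Layer $0$ builds \emph{guards}, one for each $y_j$. The guard for $y_j$ checks all of $\Phi_x$ and compares its own bit with $y_j$. Layers $1,\dots,8$ build \emph{wires}, which carry bits between guards.

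\subsection{Wires}

A wire of bounded width could be bent into a closed loop, creating a bit that no guard controls. We prevent this by running a binary counter along each wire.

Layers $1,\dots,8$ have the directions north, east, west, south, west, north, north, north, in this order. Name the sides of a cell back, front, right and left, relative to the direction of its layer. The ports of a wire cell have labels in $\{0,1\}$, thought of as digits at the back and front and as carries at the right and left. They must satisfy
\[
\text{back}+\text{right}=\text{front}+2\cdot\text{left}.
\]
Ports may be absent. An absent back or left port counts as $0$, an absent right port counts as $1$, and an absent front port may take either value. A cell with no back port is a \emph{start cell}.

A rectangle of width $h$ and length less than $2^h$ can be filled with matching cells, whose successive cross sections count in binary. We call such a rectangle a \emph{wire}.

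\subsection{Guards}

Every guard cell has a west port and an east port. There are ten kinds of \emph{wall cells}, numbered $0,\dots,9$. They have both a south and a north port, whose labels occur only on walls with the same number. Every other guard cell belongs to one of the \emph{sectors} $0,\dots,9$, and all its labels record that sector. Sector $i$ lies east of wall $i$. A row of cells in sector $i$ ends with a special label, which is the west label of wall $i+1$ modulo $10$.

A cell with no south port may occur only directly east of a wall cell. We enforce this by its west label. In sectors $0,\dots,8$, the same applies to a cell with no north port. Thus columns begin and end next to a wall. Sector $9$, the \emph{yard}, contains only blank columns, which begin next to wall $9$ and may end anywhere.

Each wall is to run from the label \textsf{start} to the label \textsf{done}. Wall $9$ may make this change at any cell. Sectors $0,\dots,8$ use copies of one finite set of cells, the \emph{program}, which we now specify.

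A \emph{row} is a matching west-to-east sequence of cells that begins with a wall cell and ends with the special label. A \emph{run} is a sequence of rows in which the north labels of each row are the south labels of the next. The first row has the single south label \textsf{start}, and the last has the single north label \textsf{done}.

Labels may be \emph{flagged} by wire layers, and cells may carry \emph{commands}. There are three kinds of commands:
\begin{itemize}
\item \emph{copy}$_c$, for $c\in\{6,7,8\}$: the bit of layer $c$ equals the bit of layer $5$;
\item \emph{tie}: the bit of layer $0$ equals the bit of layer $5$;
\item \emph{test}: the bits of layers $6,7,8$ satisfy a clause with a specified sign pattern.
\end{itemize}

\begin{definition}[Checking run]
A run \emph{checks} $(x,j)$ if it has the following flags and commands, and no others. It has $n$ \emph{data rows}, in which all horizontal connections are flagged $5$. The $j$th data row contains a tie. Each clause of $\Phi_x$, with variables $y_{i_1},y_{i_2},y_{i_3}$, has its own column, which contains the test for that clause above all data rows. For $\ell=1,2,3$, this column has the command copy$_{5+\ell}$ in data row $i_\ell$, and is flagged $5+\ell$ from there up to the test.
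\end{definition}

\begin{lemma}\label{lem:program}
There is a program such that every run checks some pair $(x,j)$, which can be recovered from the run in polynomial time. Conversely, given $x$, $j$ and $h$, one can construct a run checking $(x,j)$ in time polynomial in $|x|+h$. In this run the data rows and clause columns lie in a fully tiled rectangle, at distance at least $h$ from its boundary and from parallel data rows or clause columns.
\end{lemma}
\begin{proof}
We use the standard simulation of a one-tape nondeterministic Turing machine by square tiles, with one step per row. The wall label records one of three stages. In the first stage, each row adds one blank tape cell next to the wall. In the second, the machine runs on this tape. The third stage can begin only when the machine accepts, and each of its rows removes one tape cell next to the wall.

The machine guesses $x$, $j$ and $h$, computes $\Phi_x$, and assigns suitably spaced tape cells to the clauses. For $i=1,\dots,n$, it marks the occurrences of $y_i$ in those cells, waits at least $h$ steps, and announces a data row. It then waits again, announces a row of tests, and accepts. Announcements reach the whole row through its horizontal labels. Marks, sign patterns and vertical flags are stored in the tape symbols. The machine never reads the bits of the cells, so the run does not depend on them.
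\end{proof}

\subsection{The tile system}

Take $m=9$. A \emph{square tile} is a nonempty collection of cells from distinct layers, subject to three rules.
\begin{enumerate}[label=(\alph*)]
\item The bit of each start cell is identified with the bit of one chosen cell of a lower layer in the same tile.
\item If a guard port is flagged $c$, then the tile has a cell of layer $c$ with a port on that side.
\item The tile contains all layers mentioned in the commands of its guard cell. Its weight is $1$ if these commands hold and $0$ otherwise.
\end{enumerate}
A tile without commands has weight $1$. We discard tiles whose weight is identically zero.

The ports of the cells on one side form a single port of the tile. Its type records whether it is horizontal or vertical, which layers are present, and their labels. Its tuple contains the bits of those layers, and $0$ for the other layers. North and east ports are out-ports, and south and west ports are in-ports.

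We add two \emph{poles}, each with one bit in layer $0$ and weight $1$. The \emph{source} has ten north ports, for walls $0,\dots,9$ from west to east, all labelled \textsf{start}. The \emph{sink} has the ten corresponding south ports, labelled \textsf{done}. We also include a \emph{pinned source}, which is a source whose weight equals its bit.

This is a finite tile system. Let $F$ be the function given by \autoref{lem:encode}.

\begin{lemma}\label{lem:lower}
$\Search_V$ reduces to $\PC(F)$.
\end{lemma}
\begin{proof}
Given $x$, we lay out a tiling on the square grid. All wires have a common width $h$, polynomial in $|x|$.

For each $j\in[n]$, build guard $j$ as follows. Place nine identical runs checking $(x,j)$ side by side, followed by wall $9$ and a yard. Give each of them a tape or width of at least $4(n+1)h$ columns, using the same number for all. Every column keeps its grid position, so in the first and third stages some horizontal edges are long. End all yard columns in the last row. Attach a source below the ten walls and a sink above them. Close each row by an edge from its east end to its west end, passing below the source. These closing edges are nested. Place the $n$ guards side by side.

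Next overlay the wires. Each has its start cells inside the guard or wire from which it leaves, and takes its bit from there.
\begin{itemize}
\item Layer $1$ runs north from the yard of guard $i$.
\item Layers $2$ and $3$ run east and west from that wire, above all the guards, at a height reserved for $i$.
\item For each $i$ and $j$, layer $4$ runs south from that height into the yard of guard $j$, in columns reserved for $i$.
\item Layer $5$ runs west from this wire along the $i$th data row of guard $j$, through all nine runs.
\item Layers $6,7,8$ run north from the wires of layer $5$ along the flagged parts of the clause columns.
\end{itemize}
By the spacing in \autoref{lem:program}, wires in the same layer are disjoint and no wire meets a long edge. All lengths are polynomial in $|x|+h$, so we can choose $h$ to make them less than $2^h$.

The bits $y_1,\dots,y_n$ of the guards determine all other bits. The copies and ties then hold automatically, and the tests hold exactly when $\Phi_x(y)$ is true. So the value of the tiling is $1$ if $x$ has a witness and $0$ otherwise. Pinning the source of guard $i$ reveals $y_i$. Now apply \autoref{lem:encode}.
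\end{proof}

\subsection{Finding a verifier in an arbitrary instance}

Fix any instance of the oriented problem $\PC(\{F_T\})$ and any consistent linear conditions, and form the live graph. Call a cell or pole \emph{live} if its bit is live. By \autoref{thm:cable}, every port of a live cell or pole is joined to an opposite port of a live cell or pole, in the same layer and with the same label.

We repeatedly use one consequence of the Jordan curve theorem: two closed curves that cross cannot do so in the same direction at every crossing.

\begin{lemma}\label{lem:wire}
If some bit is live, then some guard cell or pole is live.
\end{lemma}
\begin{proof}
By rule (a), it suffices to show that a wire layer with a live cell has a live start cell. Suppose it does not. Every live cell of the layer then has a predecessor through its back port, and has at most one successor. So the live cells lie on disjoint simple closed curves, running from back to front.

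The transverse lines, running from right to left, cross each of these curves in only one direction. They therefore cannot be closed. So some live cell has no right port, and it receives a carry.

Let $\gamma_1$ be a closed curve that receives a carry. The digit changes somewhere along $\gamma_1$. Since the curve is closed, the digit changes from $1$ to $0$ at some cell. That cell must pass a carry through a left port, and the carry enters another closed curve $\gamma_2$ from its right. The region to the left of $\gamma_2$ is then strictly contained in the region to the left of $\gamma_1$. Repeating this gives infinitely many distinct curves, a contradiction.
\end{proof}

\begin{lemma}\label{lem:guard}
If some bit is live, then one can find in polynomial time a live guard bit $g$ and a pair $(x,j)$ with the following property. For every assignment that satisfies the linear conditions and gives all tiles nonzero weight, $\Phi_x$ has a satisfying assignment $y$ with $y_j=g$.
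\end{lemma}
\begin{proof}
Following east ports partitions the live guard cells into disjoint simple closed curves, which we call \emph{rings}. Each ring has a south side and a north side. Each ring also has a cell with a south port, because a cell without one directly follows a wall cell.

We first show that some pole is live. If none is, then a ring exists by \autoref{lem:wire}. Choose a ring whose south side is minimal under inclusion. Any of its south ports is joined to a north port of another ring, and that ring has a strictly smaller south side. This is a contradiction.

Following north ports from wall cells traces out \emph{walls}. A wall crosses rings only from south to north, so it cannot be closed. Hence every live wall cell lies on a wall running from a live source to a live sink.

The live poles and their walls thus form a nonempty, loopless, $10$-regular plane multigraph. At each pole, mark the corner between walls $9$ and $0$. By \autoref{lem:euler}, this graph has a face $\Delta$ bounded by two walls, numbered $i$ and $i+1$ with $i\le8$, that run from one source to one sink. The interior of $\Delta$ contains no live pole and no live wall cell.

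Starting from each cell of wall $i$, follow its ring east into $\Delta$. The ring can leave $\Delta$ only through wall $i+1$, since it enters each wall from the west. This gives disjoint rows that cut $\Delta$ into strips.

Any other live cell of sector $i$ inside $\Delta$ lies on a ring that meets no wall. All cells of such a ring have both vertical ports. Choose such a ring that bounds a minimal disc in $\Delta$. The ports pointing into this disc are all north ports or all south ports, so they cannot be joined to one another. They must lead to cells of sector $i$ on a smaller ring, a contradiction. So the strips contain no live cells of sector $i$.

By planarity, the north ports of each row are now joined, in order, to the south ports of the next. The first row has no south port other than that of its wall cell, which is labelled \textsf{start}. Likewise the last row has only the north label \textsf{done}. The rows therefore form a run, and by \autoref{lem:program} it checks a pair $(x,j)$ that we can recover.

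All cells of this run have guard bits with the same state. Let $g$ be one of these bits. Each connection in the run is an edge of the live graph, so its \emph{entire} tuple has the same states at both ends. This includes the bits of other layers, whether or not they are live. By rule (b), the $i'$th data row carries a single value $y_{i'}$ for each $i'\in[n]$, and each flagged column carries its values unchanged up to the test. If all commands hold, then $y$ satisfies $\Phi_x$ and $y_j=g$.
\end{proof}

\begin{proof}[Proof of \autoref{thm:search}]
By Lemmas \ref{lem:encode} and \ref{lem:lower}, it remains to evaluate an instance of $\PC(\{F_T\})$ with an oracle for $\Search_V$. We maintain linear conditions that hold in every nonzero term of \eqref{eq:expand}. If they ever become inconsistent, we output $0$.

While some bit is live, find $g$ and $(x,j)$ as in \autoref{lem:guard} and query $\Search_V(x)$. If $x$ has no witness, every term vanishes, and we output $0$. Otherwise compute the unique satisfying assignment $y$ of $\Phi_x$. Every nonzero term has $g=y_j$, so we add this condition. This removes one parameter.

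After linearly many steps all bits are constant. At most one term of \eqref{eq:expand} remains, and we evaluate it.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of \autoref{cor:main}]
For (i), let the witness for an integer $x\ge2$ be its sorted list of prime factors, in a canonical encoding of fixed length. This is an unambiguous verifier, because primality is in P~\cite{aks}.

For (ii), we use Ladner's delayed diagonalization~\cite{ladner}. If $\mathrm P\ne\mathrm{UP}$, then some $s=\Search_V$ is not in FP. For a set $D\in\mathrm P$, let $s_D$ agree with $s$ on $D$ and equal $\bot$ elsewhere. This is again the search function of an unambiguous verifier.

Enumerate the clocked polynomial-time oracle machines $M_0,M_1,\dots$. Requirement $2e$ says that $M_e^{\varnothing}$ does not compute $s_D$. Requirement $2e+1$ says that $M_e^{s_D}$ does not compute $s$. Put $D=\{x:\rho(|x|)\text{ is even}\}$, where $\rho(0)=0$. To define $\rho(k+1)$, spend $k$ steps on an exhaustive search for an input showing that requirement $\rho(k)$ holds, using only $\rho(0),\dots,\rho(k)$. Set $\rho(k+1)=\rho(k)+1$ if one is found, and $\rho(k+1)=\rho(k)$ otherwise. Then $D\in\mathrm P$.

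If $\rho$ were eventually constant, the corresponding requirement would fail. Then $D$ would be cofinite or finite, according to the parity of that constant, and in either case $s$ would be in FP. So all requirements hold. Thus $s_D$ is not in FP and $s$ does not reduce to $s_D$. Since $s$ reduces to \#SAT, the function $s_D$ is not \#P-hard. Apply \autoref{thm:search} to $s_D$.

For (iii), let $G$ have an undecidable word problem, as given by the Novikov--Boone theorem~\cite{rotman}. The words trivial in $G$ are recursively enumerable, so the nontrivial words are not. If $\mathrm{FP}\ne\#\mathrm P$, then \autoref{thm:word} says that $F_w$ is tractable, in either convention, exactly when $w\ne1$.
\end{proof}

\section{Remaining Questions}

By \autoref{cor:main}(iii), no recursively enumerable list of tractable families can be complete on three elements, unless $\mathrm{FP}=\#\mathrm P$. In particular, matchgates cannot be universal there in any form that has a decidable criterion.

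The proof of \autoref{thm:search} needs the absence of mirror tiles. Gluing a tile to its mirror tile would create live bits that no guard controls. We do not know whether $\PCu$ with real values has problems of intermediate complexity. If it has a dichotomy, then \autoref{thm:word} shows that the criterion is undecidable.

Our functions on three elements have large arity and take negative values. The results therefore leave open the classification of nonnegative functions on three elements, and of planar graph homomorphisms to symmetric matrices with mixed signs.

\end{document}
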